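\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sG}{\mathsf G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ub}{\underline\beta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
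\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}

\title{Asymptotic almost periodicity of all solutions of the focusing Nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long time behavior of every solution $u$ of the focusing cubic Nonlinear Schr\"odinger equation on the circle. For any datum in $H^s$, $s\geq0$, there are two almost periodic solutions $u_\pm$ such that $u(t)-u_\pm(t)=O(1/|t|)$ in $H^{s+1}$ as $t\to\pm\infty$. No smallness, genericity or finite gap assumption is made.

The proof uses non-canonical coordinates, built from the spectral projectors of the Lax operator, in which the flow is a rotation on a torus times a linear flow on a finite dimensional Grassmannian. We control them by a large data version of the tame majorant estimates of Maspero \cite{Mas}.
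\end{abstract}

\section{Introduction and statement of the main result}

\subsection{Introduction}

The focusing cubic Nonlinear Schr\"odinger equation (fNLS) on the circle,
\begin{equation}\label{nls}
i u_t=-u_{xx}-2|u|^2u,\qquad x\in\T:=\R/\Z,
\end{equation}
has a Lax pair \cite{ZS} and is globally well posed in $L^2$ \cite{B93}. For the defocusing equation integrability gives a complete picture of the dynamics: there are Birkhoff coordinates on the whole phase space \cite{GK}, and every solution is almost periodic in time. For \eqref{nls} this is false. Plane waves of large amplitude are unstable, and the Akhmediev breather \cite{AK} leaves such a wave at $t=-\infty$ and returns to it, with a different phase, at $t=+\infty$. Darboux transformations produce similar orbits, homoclinic to more general tori \cite{EFM,LM}.

These examples raise the question whether almost periodicity can fail in any other way. Does every solution of \eqref{nls} approach an almost periodic one? This is the counterpart on the circle of the soliton resolution problem. The answer is known for small data, for data satisfying a simplicity condition on the spectrum of the Lax operator, and for explicit families of solutions. The remaining data have infinitely many open gaps and multiple non-real eigenvalues of arbitrary order. Birkhoff coordinates are not available there.

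In this paper we give a positive answer for all data in $L^2$, with a rate of convergence and a gain of one derivative.

We adapt an estimate from the work of Maspero \cite{Mas} on small solutions of the defocusing equation, which builds on \cite{KP}. There, non-canonical coordinates are read off from unitarily normalized bases of the spectral subspaces of the Lax operator. Their Taylor series are replaced by majorant series, and these are shown to be tame, that is, linear in the highest norm. The majorant estimate turns out to hold at high frequencies for potentials of any size. It supplies the summability needed to normalize the Floquet eigenvectors on the whole spectral curve at once, including its singular points. The resulting coordinates are not canonical, but they linearize the flow.

\subsection{Main result}

By the solution of \eqref{nls} with datum $u_0\in L^2(\T)$ we mean the one constructed in \cite{B93}. It belongs to $C(\R,L^2)$, conserves the $L^2$ norm, is smooth if $u_0$ is smooth, and depends continuously on $u_0$, locally uniformly in time. A bounded continuous function from $\R$ to a Banach space is \emph{almost periodic} if its translates form a relatively compact set for the uniform norm.

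For $v\in L^2(\T)$ and $\lambda\in\C$ let $Y(x,\lambda;v)$ be the solution of the Zakharov--Shabat system
\begin{equation}\label{zs}
Y_x=U(v)Y,\qquad Y|_{x=0}=I,\qquad U(v):=\begin{pmatrix}-i\lambda&v\\-\bar v&i\lambda\end{pmatrix}.
\end{equation}
The monodromy matrix is $M(\lambda;v):=Y(1,\lambda;v)$, and the discriminant is the entire function $\Delta(\lambda;v):=\frac12\operatorname{tr}M(\lambda;v)$. The \emph{periodic eigenvalues} of $v$ are the zeros of $\Delta^2-1$, and their \emph{multiplicity} is their order as zeros. They are constants of motion, and only finitely many of them are both non-real and multiple.

We call $v'$ a \emph{Darboux transform} of $v$ if there is a matrix $X(x,\lambda)$, periodic in $x$ and rational in $\lambda$, such that
\begin{equation}\label{darboux}
X_x=U(v')X-XU(v),\qquad \det X=1,\qquad X(x,\infty)=I,
\end{equation}
and whose poles are among the multiple non-real periodic eigenvalues of $v$.

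\begin{theorem}\label{main}
Let $s\geq0$, $u_0\in H^s(\T)$, and let $u$ be the solution of \eqref{nls} with datum $u_0$. There exist two solutions $u_+,u_-$ of \eqref{nls} with the following properties.
\begin{itemize}
\item[(i)] $u_+$ and $u_-$ are almost periodic as functions $\R\to H^s(\T)$.
\item[(ii)] There is $C=C(u_0,s)$ such that
\begin{equation}\label{rate}
\|u(t)-u_\pm(t)\|_{H^{s+1}}\leq\frac{C}{1+|t|},\qquad \pm t\geq0 .
\end{equation}
\item[(iii)] For every $t$, $u(t)$ is a Darboux transform of $u_\pm(t)$, and it has the same discriminant.
\item[(iv)] If the non-real periodic eigenvalues of $u_0$ have multiplicity at most two, the decay in \eqref{rate} is exponential. If they are all simple, then $u=u_+=u_-$.
\end{itemize}
The solutions $u_\pm$ are uniquely determined by (i) and (ii).
\end{theorem}

The content of the theorem is that (i)--(iii) hold for every datum. Although $u$ and $u_\pm$ are in general no better than $H^s$, their difference is one derivative smoother. In particular the convergence is uniform in $x$, even for $L^2$ data. We do not discuss whether the power of $t$ in \eqref{rate} is optimal.

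A consequence is that recurrence and almost periodicity coincide for \eqref{nls}.

\begin{corollary}\label{cor}
Let $u_0\in H^s(\T)$, $s\geq0$. The solution $u$ is almost periodic in $H^s$ if and only if $u(t_n)\to u_0$ in $L^2$ for some sequence with $|t_n|\to\infty$. Hence, for any invariant Borel probability measure on $L^2(\T)$, almost every solution is almost periodic.
\end{corollary}

The last statement applies, for example, to the Gibbs measures of \cite{LRS,B94}.

Let us compare Theorem \ref{main} with earlier work. Kappeler, Lohrmann, Topalov and Zung \cite{KLTZ} constructed Birkhoff coordinates for \eqref{nls} near zero. The closest result to ours is the Arnold--Liouville theorem of Kappeler and Topalov \cite{KT20}, which gives such coordinates near large tori under a simplicity assumption on the periodic spectrum. Both papers obtain analytic canonical coordinates on open sets, which we do not, and they yield almost periodicity on those sets. The last assertion of (iv) should be credited to this line of work. The method cannot cover the whole phase space, since gauge invariant Birkhoff coordinates fail to exist near some constant potentials \cite{KT18}.

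Finite gap solutions were described in \cite{IK,Pr}. Spectral curves of infinite genus and their isospectral sets were studied by Schmidt \cite{Sch}. The link between non-real double eigenvalues, instability and homoclinic orbits goes back to \cite{EFM,LM}, and the recurrence of solutions close to an unstable plane wave is analyzed in \cite{GS}. To our knowledge, no description of the long time behavior of all solutions was available, even for smooth data. We also note that without exact periodicity in $x$, almost periodicity in time can fail even for the defocusing equation \cite{LP}.

Several of our tools are borrowed. The reduction in Lemma \ref{lem:gap} is the one of \cite{DM,KST}, where the regularity of a potential is characterized by the decay of its gaps. The use of characters of a fundamental group as angles comes from Sodin and Yuditskii \cite{SY} and from the bundle shifts of Abrahamse and Douglas \cite{AD}. The description of the flow as a multiplication operator acting on a Grassmannian is in the spirit of Segal and Wilson \cite{SW}.

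\subsection{Scheme of the proof}

The first step is a tame majorant estimate for the perturbation series of the gaps. It shows that the isospectral set of $u_0$ is compact in $H^s$, and that the Blaschke product $B$ formed with the periodic eigenvalues in the upper half plane tends to $1$ in modulus, at a power rate, as $\Im\lambda\to\infty$.

The second step is to choose a Floquet eigenvector $\psi$, holomorphic on the spectral curve over the upper half plane and of length one over the real axis. It satisfies
\[
|B|^{1/2}\leq|\psi|\leq1,
\]
a bound which depends only on the spectrum and so does not deteriorate in time. The vector $\psi$ is multivalued, and its monodromy provides the angles. At a singular point of the curve its components span a subspace of a finite dimensional space of jets, and this provides a point of a Grassmannian. A Liouville argument shows that these data determine the potential. Both evolve linearly, and a linear flow on a Grassmannian is asymptotically quasi-periodic.

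Section \ref{sec:tame} contains the first step and Section \ref{sec:appl} the second. Appendix \ref{app:T} constructs the time transfer matrix for $L^2$ solutions, and Appendix \ref{app:tech} contains two elementary lemmas.

\section{Tame majorant estimates on isospectral sets}\label{sec:tame}

We write $y:=\Im\lambda$, $\C_+:=\{y>0\}$ and $\la k\ra:=1+|k|$. The $L^2$ norm is $\|\cdot\|$, while $|\cdot|$ is the Euclidean norm of a vector or the operator norm of a matrix. We fix $u_0\in H^s(\T)$, put $\Delta:=\Delta(\cdot\,;u_0)$, and define the isospectral set
\[
\cK:=\{v\in L^2(\T):\ \Delta(\cdot\,;v)=\Delta\}.
\]
Constants may depend on $u_0$ and $s$, but they are uniform over $v\in\cK$.

\subsection{Floquet theory}

We use two standard facts.

\begin{itemize}
\item[(H1)] \textbf{Symmetry.} For a matrix function $A$ put $A^\sharp(\lambda):=J\overline{A(\bar\lambda)}J^{-1}$, where $J:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $Y^\sharp=Y$ and $\det Y=1$, so $Y\in SU(2)$ for real $\lambda$. Differentiating the length of a solution of \eqref{zs} gives $|Y^{\pm1}|\leq e^{|y|}$ for $0\leq x\leq1$.

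\item[(H2)] \textbf{Periodic eigenvalues.} One has $\Delta(\lambda)=\cos\lambda+o(e^{|y|})$ as $|\lambda|\to\infty$, see \cite{GK}. By Rouch\'e's theorem there is $N_0$ such that $\Delta^2-1$ has exactly two zeros in each disc $|\lambda-\pi n|<1/2$, $|n|\geq N_0$, and finitely many elsewhere. In the $n$-th disc they solve $\Delta=(-1)^n$.
\end{itemize}

By (H1), $\Delta$ is real and $|\Delta|\leq1$ on $\R$, so real zeros of $\Delta^2-1$ have even order. Hence the two zeros in the $n$-th disc are $\lambda_n$ and $\bar\lambda_n$, with
\[
\gamma_n:=\Im\lambda_n\geq0 .
\]
We denote by $Z$ the set of zeros of $\Delta^2-1$ in $\C_+$, and by $S\subset Z$ the set of multiple ones. The set $S$ is finite.

\begin{lemma}\label{lem:ric}
Let $\varrho>0$. There are $y_1\geq1$ and $C$ such that, for $\|v\|\leq\varrho$ and $y\geq y_1$, there exist periodic functions $r_1,r_2$ with $|r_j|\leq Cy^{-1/2}\leq1/2$ and
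\begin{equation}\label{floquet}
Y(x)\,\Xi(0)=\Xi(x)\diag\Big(e^{-i\lambda x+\int_0^xvr_1},\ e^{i\lambda x-\int_0^x\bar vr_2}\Big),\qquad \Xi:=\begin{pmatrix}1&r_2\\r_1&1\end{pmatrix}.
\end{equation}
As elements of $C(\T)$ they are holomorphic in $\lambda$ and continuous in $v$. The function $\alpha(\lambda):=\int_0^1\bar vr_2$ and the norm $\|v\|$ are determined by $\Delta(\cdot\,;v)$, and
\begin{equation}\label{mass}
\|v\|^2=-\lim_{y\to\infty}2y\,\alpha(iy).
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{floquet} amounts to the Riccati equations
\begin{equation}\label{riccati}
(\partial_x-2i\lambda)r_1=-\bar v-vr_1^2,\qquad(\partial_x+2i\lambda)r_2=v+\bar vr_2^2 .
\end{equation}
For $y\geq1$ the operators $(\partial_x\pm2i\lambda)^{-1}$ have norm at most $Cy^{-1/2}$ from $L^2(\T)$ to $C(\T)$, and at most $1/(2y)$ on $L^2(\T)$. So \eqref{riccati} is solved by contraction if $y_1$ is large, and we may assume $|\alpha|\leq1/2$. Then $e^{i\lambda-\alpha}$ is the eigenvalue of $M$ of modulus less than one, so $\Delta(\cdot\,;v)$ determines $\alpha$. Finally $\alpha(iy)=\int\bar v(\partial_x-2y)^{-1}v+O(y^{-2})$, which gives \eqref{mass}.
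\end{proof}

We apply the lemma with $\varrho=\|u_0\|+1$ and set
\[
y_0:=2y_1,\qquad\Pi:=\{y\geq y_0\},\qquad I_n:=\{\pi(n+\tfrac12)+iy:\ 0<y\leq y_0\}.
\]
All points of $Z$ have imaginary part less than $y_0/2$. The segments $I_n$ will be used only for large $|n|$, when they are at distance at least $1$ from $Z$ and $|\Delta^2-1|\geq1/2$ on them.

\subsection{The tame majorant estimate}

Write $v=\sum_k\xi_ke^{-2\pi ikx}$. A \emph{$K$-weight} is a positive even sequence $w$, nondecreasing in $|k|$, with $w_{2k}\leq Kw_k$. We put $\|v\|_w^2:=\sum_kw_k^2|\xi_k|^2$. For $m\geq1$ define
\begin{equation}\label{majorant}
\ub_n^m:=\sum_{j_1,\dots,j_{2m}\in\Z}\frac{|\xi_{k_1}|\cdots|\xi_{k_{2m+1}}|}{\la j_1\ra\cdots\la j_{2m}\ra},\qquad\ub_n:=\sum_{m\geq1}\ub_n^m,
\end{equation}
where $k_l:=n-j_{l-1}-j_l$ and $j_0=j_{2m+1}:=0$. Up to a change of indices, the kernel in \eqref{majorant} is the kernel $\mathfrak f_{2m+1}$ of \cite{Mas}. There the series converges because $v$ is small. Here we spend a fraction of each denominator to obtain smallness at high frequencies.

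For $N\geq3$ let $\eta_k:=|\xi_k|$ if $|k|\geq N/3$, and $\eta_k:=(3/N)^{1/8}|\xi_k|$ otherwise. Put
\[
\epsilon_N(v):=\|\eta\|_{\ell^2},\qquad R_*:=\Big(\sum_j\la j\ra^{-3/2}\Big)^{1/2}.
\]
Then $\epsilon_N\to0$ uniformly on compact subsets of $L^2$. Moreover
\begin{equation}\label{gain}
\frac{|\xi_{n-j-l}|}{\la j\ra^{1/8}\la l\ra^{1/8}}\leq\eta_{n-j-l}\qquad\text{for }|n|\geq N,
\end{equation}
because $|n-j-l|<N/3$ forces $\max(|j|,|l|)>N/3$.

\begin{lemma}\label{lem:tame}
If $w$ is a $K$-weight and $5KR_*\epsilon_N(v)\leq1$, then
\[
\Big(\sum_{|n|\geq N}w_n^2\,\ub_n^2\Big)^{1/2}\leq\frac16\|v\|_w .
\]
\end{lemma}

\begin{proof}
Apply \eqref{gain} to each factor $|\xi_{k_l}|$. This leaves the power $3/4$ of each denominator, so by the Cauchy--Schwarz inequality
\[
(\ub_n^m)^2\leq R_*^{4m}\sum_{j_1,\dots,j_{2m}}\eta_{k_1}^2\cdots\eta_{k_{2m+1}}^2 .
\]
The map $(n,j_1,\dots,j_{2m})\mapsto(k_1,\dots,k_{2m+1})$ is a bijection of $\Z^{2m+1}$, and $n=k_1-k_2+\dots+k_{2m+1}$. Since $2m+1\leq4^m$, we have $w_n\leq K^{2m}\max_lw_{k_l}$. Therefore
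\[
\sum_{|n|\geq N}w_n^2(\ub_n^m)^2\leq4^m(KR_*\epsilon_N)^{4m}\|v\|_w^2\leq(2/25)^{2m}\|v\|_w^2 .
\]
Take square roots and sum over $m\geq1$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $v\in\cK$, $N\geq\max(N_0,3)$ and $8R_*^2\epsilon_N(v)\|v\|\leq1$. Then for $|n|\geq N$
\[
\gamma_n\leq2|\xi_n|+6\ub_n,\qquad|\xi_n|\leq\tfrac32\gamma_n+3\ub_n .
\]
\end{lemma}

\begin{proof}
For $\lambda=\lambda_n$ the system \eqref{zs} has a nonzero vector solution with Floquet multiplier $(-1)^n$. Write its components as $\sum_jf_je^{i(2\pi j-\pi n)x}$ and $\sum_jg_je^{i(\pi n-2\pi j)x}$, with $f,g\in\ell^1$. With $z=\lambda-\pi n$ and the symmetric matrix $\sH:=(\xi_{n-j-l})_{j,l}$, the system reads
\begin{equation}\label{hankel}
(z+2\pi j)f_j=-i(\sH g)_j,\qquad(z+2\pi j)g_j=-i(\bar\sH f)_j .
\end{equation}
For $|z|\leq1$ let $\sG$ be the diagonal matrix with entries $(z+2\pi j)^{-1}$ for $j\neq0$, and $0$ for $j=0$. Its entries are bounded by $\la j\ra^{-1}$. Let $e_0$ be the basis vector with index $0$. By \eqref{gain} and the Cauchy--Schwarz inequality,
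\[
\|\sH\|_{\ell^1\to\ell^2}\leq\|v\|,\qquad\|\sG\bar\sH\sG\|_{\ell^2\to\ell^1}\leq R_*^2\epsilon_N,\qquad\|\sG\bar\sH e_0\|_{\ell^1}\leq R_*\epsilon_N .
\]
So $\sG\bar\sH\sG\sH$ has norm at most $1/8$ on $\ell^1$, and we can define
\[
a(z):=\big[\sH(1+\sG\bar\sH\sG\sH)^{-1}\sG\bar\sH\big]_{00},\qquad\beta(z):=\big[\sH(1+\sG\bar\sH\sG\sH)^{-1}\big]_{00}.
\]
For $|z|\leq1$ the Neumann series gives $|a|\leq1/4$ and $|\beta-\xi_n|\leq\ub_n$. Transposing each term of the series shows that $a$ is unchanged when $\sH$ and $\bar\sH$ are exchanged. Thus $a$ is real on the real axis.

The equations \eqref{hankel} with $j\neq0$ express $f,g$ linearly in terms of $(f_0,g_0)$, which is therefore nonzero. The equations with $j=0$ become
\[
(z+a)f_0=-i\beta(z)g_0,\qquad(z+a)g_0=-i\overline{\beta(\bar z)}f_0 .
\]
Hence, at $z=\lambda_n-\pi n$, the number $\zeta:=z+a(z)$ satisfies $\zeta^2=-\beta(z)\overline{\beta(\bar z)}$, and so
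\[
\big|\zeta-i|\xi_n|\big|\cdot\big|\zeta+i|\xi_n|\big|\leq2|\xi_n|\ub_n+\ub_n^2 .
\]
The larger factor is at least $|\xi_n|$. Distinguishing the cases $\ub_n\leq|\xi_n|$ and $\ub_n>|\xi_n|$, we see that the smaller one is at most $3\ub_n$. Thus $\big||\Im\zeta|-|\xi_n|\big|\leq3\ub_n$. By Cauchy's estimate $|a'|\leq1/2$ for $|z|\leq1/2$, whence $\gamma_n/2\leq|\Im\zeta|\leq3\gamma_n/2$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:K}
The set $\cK$ is a compact subset of $H^s(\T)$, and $\sum_{|n|\geq N_0}\gamma_n^2<\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ric} all elements of $\cK$ have the same $L^2$ norm. Suppose $v^k\in\cK$ and $v^k\rightharpoonup v$ in $L^2$. For fixed $\lambda$ the functions $Y(\cdot,\lambda;v^k)$ are bounded in $H^1(0,1)$, and passing to the limit in \eqref{zs} shows that they converge uniformly to $Y(\cdot,\lambda;v)$. So $v\in\cK$, the norms agree, and the convergence is strong. Thus $\cK$ is compact in $L^2$.

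Put $K:=2^{s+1}$ and fix $N$ such that Lemmas \ref{lem:tame} and \ref{lem:gap} apply to all $v\in\cK$. Let $w$ be a bounded $K$-weight. Applying the two lemmas first to $u_0$ and then to $v\in\cK$, we get
\[
\Big(\sum_{|n|\geq N}w_n^2\gamma_n^2\Big)^{1/2}\leq3\|u_0\|_w,\qquad\|v\|_w\leq w_N\|u_0\|+\tfrac92\|u_0\|_w+\tfrac12\|v\|_w .
\]
The choice $w=1$ gives $\gamma\in\ell^2$. For an arbitrary $K$-weight we use $\min(w,L)$ and let $L\to\infty$, obtaining
\[
\|v\|_w\leq2w_N\|u_0\|+9\|u_0\|_w,\qquad v\in\cK .
\]
Since $u_0\in H^s$, there is a $2$-weight $w'$ tending to infinity so slowly that $\|u_0\|_w<\infty$ for $w_k=\la k\ra^sw'_k$. A set bounded for this norm is relatively compact in $H^s$.
\end{proof}

\begin{corollary}\label{cor:B}
Let $B$ be a Blaschke product of $\C_+$ whose zeros lie in $Z$, with orders not exceeding those of $\Delta^2-1$. Then $|B|\to1$ at every point of $\R$, and
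\[
0\leq-\log|B|\leq Cy^{-1/2}\ \text{ on }\Pi,\qquad0\leq-\log|B|\leq C\ \text{ on }I_n\quad(|n|\text{ large}).
\]
\end{corollary}

\begin{proof}
Summing over the zeros $z$ with multiplicity, we have
\[
-\log|B(\lambda)|=\frac12\sum_z\log\Big(1+\frac{4y\Im z}{|\lambda-z|^2}\Big)\leq2y\sum_z\frac{\Im z}{|\lambda-z|^2}.
\]
By (H2) the last sum is bounded near each real point, and uniformly on the $I_n$. On $\Pi$ we use the Cauchy--Schwarz inequality, with $\sum(\Im z)^2<\infty$ and $\sum|\lambda-z|^{-4}\leq Cy^{-3}$.
\end{proof}

\section{Application to fNLS on $\T$}\label{sec:appl}

For a finite dimensional Hermitian space $E$ let $\Gr_m(E)$ be the Grassmannian of its $m$-dimensional subspaces. The distance between two subspaces is the norm of the difference of their orthogonal projections. We give $\cK$ the topology of $H^s$. By Proposition \ref{prop:K} it coincides there with the topology of $L^2$.

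The next theorem provides the coordinates.

\begin{theorem}\label{thm:coord}
Let $u_0\neq0$. There exist a compact metric space $\cX$, a continuous map $\cP:\cX\to\cK$ whose range contains $u_0$, and a continuous injective map
\[
\Phi=(\theta,W):\cX\to\mathfrak T\times\Gr_m(E),
\]
where $\mathfrak T$ is a compact metrizable abelian group and $\dim E<\infty$, with the following properties.
\begin{itemize}
\item[(i)] There are a continuous one parameter subgroup $\vartheta_t$ of $\mathfrak T$ and a linear operator $\cA$ on $E$ such that the range of $\Phi$ is invariant under the flow
\[
(\theta,W)\mapsto(\vartheta_t\theta,\ e^{t\cA}W).
\]
The map $\cP\circ\Phi^{-1}$ sends the trajectories of this flow to solutions of \eqref{nls}.
\item[(ii)] Let $(\theta,W)$ and $(\theta,W')$ be in the range of $\Phi$, and let $v,v'$ be their images under $\cP\circ\Phi^{-1}$. Then $v'$ is a Darboux transform of $v$, and
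\[
\|v'-v\|_{H^{s+1}}\leq C\dist(W,W').
\]
\item[(iii)] If $S$ is empty, then $E=\{0\}$. If all points of $S$ are double zeros, then $\cA$ is diagonalizable.
\end{itemize}
\end{theorem}

We first deduce from it the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $u_0\neq0$, and we treat $t\to+\infty$, the other case being identical. Let $(\theta,W)$ be the coordinates of a point of $\cX$ over $u_0$. Lemma \ref{lem:gr} provides a one parameter subgroup $\kappa_t$ of a finite dimensional torus and a continuous map $\cW$, defined on its closure, such that $W_+:=\cW(1)$ satisfies
\begin{equation}\label{grass}
e^{t\cA}W_+=\cW(\kappa_t)\quad(t\in\R),\qquad\dist(e^{t\cA}W,e^{t\cA}W_+)\leq\frac C{1+t}\quad(t\geq0).
\end{equation}
The closure $\mathfrak H$ of $\{(\vartheta_t,\kappa_t):t\in\R\}$ is a compact metrizable group, so there are $t_n\to+\infty$ such that $(\vartheta_{t_n},\kappa_{t_n})$ tends to the identity. Then $(\vartheta_{t_n}\theta,e^{t_n\cA}W)\to(\theta,W_+)$. The range of $\Phi$ is closed, so it contains $(\theta,W_+)$. By Theorem \ref{thm:coord}(i),
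\[
u_+(t):=\cP\circ\Phi^{-1}\big(\vartheta_t\theta,\cW(\kappa_t)\big)
\]
is a solution of \eqref{nls}. Since $\cX$ is compact, $\Phi^{-1}$ is continuous. Hence $u_+$ is the restriction to a one parameter subgroup of a continuous function $\mathfrak H\to H^s$, and so it is almost periodic.

At each time, $u(t)$ and $u_+(t)$ have the same coordinate in $\mathfrak T$. Items (ii) and (iii) thus follow from Theorem \ref{thm:coord}(ii) and \eqref{grass}. Item (iv) follows from Theorem \ref{thm:coord}(iii) and the last statement of Lemma \ref{lem:gr}. Uniqueness holds because an almost periodic function tending to zero at $+\infty$ vanishes identically.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Almost periodic functions are recurrent. Conversely, suppose $u(t_n)\to u_0$ with, say, $t_n\to+\infty$. Then $u_+(t_n)\to u_0$ in $L^2$, so $u_+(t+t_n)\to u(t)$ for every $t$, by continuity of the flow. A subsequence of the translates $u_+(\cdot+t_n)$ converges uniformly in $H^s$, and its limit $u$ is almost periodic. The last claim follows from the Poincar\'e recurrence theorem.
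\end{proof}

\subsection{Proof of Theorem \ref{thm:coord}}

The equation enters only through the following lemma, proved in Appendix \ref{app:T}. We write $v(t)$ for the solution with datum $v$, and $\Xi_v$ for the matrix $\Xi(0)$ of Lemma \ref{lem:ric}. The function
\[
\Lambda(\lambda):=2i\lambda^2-4\lambda\alpha(\lambda)-2i\|v\|^2,\qquad\lambda\in\Pi,
\]
is the same for all $v\in\cK$.

\begin{lemma}\label{lem:T}
For $v\in\cK$ and $t\in\R$ there is an entire matrix function $T(\lambda)=T(t,\lambda;v)$ such that
\[
\det T=1,\qquad T^\sharp=T,\qquad M(\cdot\,;v(t))=T\,M(\cdot\,;v)\,T^{-1}.
\]
In particular $v(t)\in\cK$. For $0\leq y\leq y_0$ one has $\log|T|\leq C(1+|\lambda|^2)$, and on $\Pi$
\begin{equation}\label{Tasy}
T\,\Xi_v=\Xi_{v(t)}\diag(a_1,a_2),\qquad a_j=\exp\big((-1)^jt\Lambda+O(y^{-1/2})\big).
\end{equation}
The constants may depend on $t$.
\end{lemma}

\paragraph{The spectral curve.}
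Let $\Sigma$ be the smooth Riemann surface of the Floquet multiplier $\mu=\Delta+\sqrt{\Delta^2-1}$ over $\C_+$. The projection $\lambda:\Sigma\to\C_+$ has degree two and is branched over the zeros of $\Delta^2-1$ of odd order. We denote by $\tau$ the involution exchanging the sheets.

The surface $\Sigma$ is connected. Otherwise all zeros of $\Delta^2-1$ in $\C$ would have even order, and $\mu$ would be an entire function of exponential type without zeros. Then $\alpha$ would be affine, hence zero, and \eqref{mass} would give $u_0=0$.

Over $\Pi$ there are two sheets $\Pi_1,\Pi_2$, where $\Pi_j$ corresponds to the $j$-th column of $\Xi$. Choose disjoint small closed discs $D_z\subset\C_+\setminus\Pi$ centered at the points $z\in S$ and containing no other point of $Z$. Let $\widetilde\Sigma$ be the universal cover of $\Sigma$ and $\Gamma$ its countable group of deck transformations. The sets $\Pi_1$, $\Pi_2$ and the components of the $\lambda^{-1}(D_z)$ are simply connected. We fix a lift of each of them to $\widetilde\Sigma$, so that a function on $\widetilde\Sigma$ has a well defined restriction to these sets.

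For $v\in\cK$ the spectral projector of $M=M(\cdot\,;v)$ for the eigenvalue $\mu$ is the meromorphic function on $\Sigma$
\[
Q:=\frac12\Big(I+\frac{M-\Delta}{\mu-\Delta}\Big).
\]
Dividing a nonzero column of $Q$ by a meromorphic function with the same divisor, which exists by the Weierstrass theorem on open Riemann surfaces \cite{Fo}, we obtain a holomorphic map $\psi^0:\Sigma\to\C^2\setminus\{0\}$ with $M\psi^0=\mu\psi^0$. Put $d:=\det(\psi^0,\psi^0\circ\tau)$. Then $d^2$ is a holomorphic function of $\lambda$, and
\begin{equation}\label{normQ}
|Q|=\frac{|\psi^0|\,|\psi^0\circ\tau|}{|d|}.
\end{equation}
Locally $|Q|^2\leq C/|\Delta^2-1|$, so the order of $d^2$ at any point is at most that of $\Delta^2-1$. Hence the Blaschke product $B$ with the same zeros as $d^2$ exists and satisfies Corollary \ref{cor:B}.

\begin{definition}
A \emph{frame} of $v$ with divisor $B$ is a holomorphic map $\psi:\widetilde\Sigma\to\C^2$ such that
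\begin{itemize}
\item[(F1)] $M(\lambda;v)\psi=\mu\psi$;
\item[(F2)] $\psi\circ g=\chi(g)\psi$ for $g\in\Gamma$, where $\chi:\Gamma\to S^1$ is a character;
\item[(F3)] $|\psi|\leq1$ and $|\det(\psi,\psi\circ\tau)|=|B|^{1/2}$.
\end{itemize}
\end{definition}

By (F2) both quantities in (F3) are well defined on $\Sigma$, independently of the lifts used to compute them. A frame is allowed to vanish at some points, but (F3) implies
\begin{equation}\label{twosided}
|B|^{1/2}\leq|\psi|\leq1 .
\end{equation}

\begin{lemma}\label{lem:exist}
Let $v,\psi^0,B$ be as above. There is a holomorphic function $F$ on $\widetilde\Sigma$, with $\Re F$ single valued on $\Sigma$, such that $e^{-F}\psi^0$ is a frame of $v$ with divisor $B$.
\end{lemma}

\begin{proof}
The function $\varphi:=\log|\psi^0|$ is smooth and subharmonic on $\Sigma$. By \eqref{normQ},
\[
q:=\log\big(|Q|\,|B|^{1/2}\big)=\varphi+\varphi\circ\tau-\tfrac12\log|d^2/B|
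\]
is subharmonic as well, because the last term is harmonic. It is invariant under $\tau$, so it is a function on $\C_+$.

For real $\lambda$ we have $M\in SU(2)$, so $|M-\Delta|^2=1-\Delta^2$. Thus at a real zero of $\Delta^2-1$, of order $2l$, the matrix $M-\Delta$ vanishes to order $l$. It follows that each branch of $Q$ extends holomorphically across $\R$, where it is an orthogonal projection. Hence $q\to0$ on $\R$. Moreover $Q$ is bounded on $\Pi$ by Lemma \ref{lem:ric}, and on the segments $I_n$ by (H1). Lemma \ref{lem:PL} gives $q\leq0$. Since $|Q|\geq1$,
\[
0\leq-q\leq-\tfrac12\log|B| .
\]

The greatest harmonic minorant of $-q$ on $\Sigma$ is invariant under $\tau$. It is therefore a nonnegative harmonic function on $\C_+$ lying below $-\frac12\log|B|$, and so it vanishes. By the Riesz decomposition theorem, $-q$ is the Green potential on $\Sigma$ of the Riesz measure of $\varphi+\varphi\circ\tau$. Consequently the Green potential $G\geq0$ of the Riesz measure of $\varphi$ is finite, and $G+G\circ\tau=-q$.

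The function $\varphi+G$ is harmonic. Take $F$ with $\Re F=\varphi+G$. Then $\psi:=e^{-F}\psi^0$ satisfies (F1) and (F2). Also $|\psi|=e^{-G}\leq1$, and by \eqref{normQ} we get $|\det(\psi,\psi\circ\tau)|=e^{q}/|Q|=|B|^{1/2}$.
\end{proof}

From now on $\psi^0$ and $B$ are those associated with $u_0$. We define
\[
\cX:=\{(v,\psi):\ v\in\cK,\ \psi\text{ is a frame of }v\text{ with divisor }B\},\qquad\cP(v,\psi):=v,
\]
with the topology of locally uniform convergence for $\psi$. Conditions (F1)--(F3) are closed, so $\cX$ is compact by Proposition \ref{prop:K} and Montel's theorem. By Lemma \ref{lem:exist}, $u_0\in\cP(\cX)$.

\paragraph{The coordinates.}
Let $(v,\psi)\in\cX$. By (F1) there are holomorphic functions $f_1,f_2$ on $\Pi$ such that
\begin{equation}\label{fj}
\big(\psi|_{\Pi_1},\psi|_{\Pi_2}\big)=\Xi_v\diag(f_1,f_2).
\end{equation}
By \eqref{twosided}, Corollary \ref{cor:B} and Lemma \ref{lem:ric}, we have $\log|f_j|=O(y^{-1/2})$. The gradient estimate for harmonic functions then gives $f_j'/f_j=O(y^{-3/2})$ for $y\geq2y_0$. Integrating, we find constants $c_j\in S^1$ such that
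\begin{equation}\label{cj}
f_j=c_j+O(y^{-1/2}),
\end{equation}
uniformly in $\Re\lambda$ and in $(v,\psi)\in\cX$. In particular $c_j$ is continuous on $\cX$. So is $\chi$, because $\psi\not\equiv0$. We define the \emph{angles}
\[
\theta:=(\chi,c_1,c_2)\in\mathfrak T:=\operatorname{Hom}(\Gamma,S^1)\times S^1\times S^1 .
\]

Next let $z\in S$. Choose a holomorphic function $\nu$ on $\lambda^{-1}(D_z)$ with $\nu\circ\tau=-\nu$, such that $\nu^2=\lambda-z$ if $\Sigma$ is branched over $z$, and $\nu^2=1$ otherwise. Every holomorphic function on $\lambda^{-1}(D_z)$ is uniquely of the form $h_1(\lambda)+h_2(\lambda)\nu$, with $h_1,h_2$ holomorphic. In particular
\begin{equation}\label{A}
\psi=A(\lambda)\binom1\nu,\qquad4|\nu|^2|\det A|^2=|B|,
\end{equation}
for a holomorphic $2\times2$ matrix $A$ on $D_z$. The second identity is (F3). It shows that the order $m_z$ of $\det A$ at $z$ does not depend on $(v,\psi)$. It also shows that $A$ and $A^{-1}$ are bounded on $\partial D_z$, uniformly on $\cX$.

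Let $E_z$ be the algebra of holomorphic functions on $\lambda^{-1}(D_z)$ modulo multiples of $(\lambda-z)^{m_z}$. It has dimension $2m_z$, and we fix a Hermitian norm on it. Let $W_z\subset E_z$ consist of the classes of the functions
\[
\ell_1(\lambda)\psi_1+\ell_2(\lambda)\psi_2,\qquad\ell_1,\ell_2\text{ holomorphic},
\]
where $\psi_1,\psi_2$ are the components of $\psi$. In the basis $(1,\nu)$, this is the image of the map $\ell\mapsto\ell A$ on row vectors modulo $(\lambda-z)^{m_z}$. The Smith normal form of $A$ at $z$ is $\diag((\lambda-z)^k,(\lambda-z)^l)$ with $k+l=m_z$, so this map has rank $(m_z-k)+(m_z-l)=m_z$. The rank being constant, $W_z$ depends continuously on $(v,\psi)$. We set
\[
E:=\bigoplus_{z\in S}E_z,\qquad W:=\bigoplus_{z\in S}W_z,\qquad m:=\sum_{z\in S}m_z,\qquad\Phi:=(\theta,W).
\]

The next lemma proves that $\Phi$ is injective, and item (ii) of Theorem \ref{thm:coord}.

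\begin{lemma}\label{lem:rigid}
Let $(v,\psi),(v',\psi')\in\cX$ have coordinates $(\theta,W)$ and $(\theta,W')$, and put $\delta:=\dist(W,W')$. Then $v'$ is a Darboux transform of $v$ and $\|v'-v\|_{H^{s+1}}\leq C\delta$. If $\delta=0$, then also $\psi'=\psi$.
\end{lemma}

\begin{proof}
\emph{Step 1: a rational matrix.} For $\lambda\in\C_+\setminus Z$ let $p_1,p_2\in\widetilde\Sigma$ be lifts of the two points of $\Sigma$ over $\lambda$, and put
\[
X(\lambda):=\big(\psi'(p_1),\psi'(p_2)\big)\big(\psi(p_1),\psi(p_2)\big)^{-1}.
\]
The two frames have the same character, so $X$ does not depend on the lifts, nor on their order. It is holomorphic, $\psi'=X\psi$, and $XM(\cdot\,;v)=M(\cdot\,;v')X$. By (F3),
\begin{equation}\label{Xbound}
|\det X|=1,\qquad|X|\leq2|B|^{-1/2}.
\end{equation}
At a point of $Z\setminus S$ the function $B$ has at most a simple zero, so the singularity of $X$ is removable. At a point of $S$ it is at most a pole. Since $c_j=c_j'$, formulas \eqref{fj} and \eqref{cj} give $X=I+O(y^{-1/2})$ on $\Pi$. Hence the constant $\det X$ equals $1$.

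A matrix whose columns have length at most one, and whose determinant has modulus close to one, is close to $U(2)$. By (F3), the distance from $X(\lambda)$ to $SU(2)$ therefore tends to zero as $\lambda$ approaches a real point. So the imaginary parts of
\[
X_{11}+X_{22},\qquad i(X_{11}-X_{22}),\qquad X_{12}-X_{21},\qquad i(X_{12}+X_{21})
\]
tend to zero on $\R$. By the Schwarz reflection principle $X$ extends meromorphically to $\C$, with $X^\sharp=X$ and with poles only in $S\cup\bar S$. By \eqref{Xbound} and Corollary \ref{cor:B}, $X$ is uniformly bounded for $|y|\geq y_0$ and on the lines $\Re\lambda=\pi(n+\frac12)$, $|n|$ large. By the maximum principle it is bounded near infinity. Thus $X$ is rational and $X(\infty)=I$.

\emph{Step 2: the principal parts are $O(\delta)$.} On $D_z$ we have $X=A'A^{-1}$, with $A,A'$ as in \eqref{A}. A row $a'$ of $A'$ represents an element of $W_z'$ of norm at most $C$. This element is within $C\delta$ of $W_z$. Hence
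\[
a'=\ell A+e+(\lambda-z)^{m_z}\tilde\ell,
\]
where $\ell,\tilde\ell$ are holomorphic rows and $e$ is a polynomial row of degree less than $m_z$ with coefficients $O(\delta)$. The matrix $(\lambda-z)^{m_z}A^{-1}$ is holomorphic. So the principal part of $a'A^{-1}$ at $z$ is that of $eA^{-1}$, and its coefficients are $O(\delta)$ by Cauchy's formula on $\partial D_z$. The same holds at $\bar z$ by symmetry. If $\delta=0$, then $X=I$ and $\psi'=\psi$.

\emph{Step 3: dependence on $x$.} Put
\[
X(x,\lambda):=Y(x,\lambda;v')\,X(\lambda)\,Y(x,\lambda;v)^{-1}.
\]
This matrix solves the differential equation in \eqref{darboux}, has determinant one, and is invariant under $\sharp$. It is periodic in $x$, because $X(\lambda)$ intertwines the monodromy matrices. Let $0\leq x\leq1$. By \eqref{floquet}, \eqref{fj} and \eqref{cj}, the exponentials $e^{\pm i\lambda x}$ cancel and $X(x,\lambda)=I+O(y^{-1/2})$ on $\Pi$. By (H1), $X(x,\lambda)$ is bounded for $|y|\leq y_0$ and large $|\lambda|$. So it is rational, it equals $I$ at infinity, and \eqref{darboux} holds. By Step 2 and (H1), its principal parts are $O(\delta)$ uniformly in $x$.

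Let $\mathcal C$ be a fixed circle enclosing $S\cup\bar S$. The matrix $D:=X(x,\lambda)-I$ is the sum of its principal parts, so $|D|\leq C\delta$ on $\mathcal C$. Expand \eqref{darboux} at $\lambda=\infty$. The constant term of the $(1,2)$ entry gives the first of the identities
\begin{equation}\label{D}
v'(x)-v(x)=\frac1\pi\oint_{\mathcal C}D_{12}(x,\lambda)\,d\lambda,\qquad D_x=U(v')D-DU(v)+U(v')-U(v).
\end{equation}
Let $\mathcal N_r:=\sup_{\lambda\in\mathcal C}\|D(\cdot,\lambda)\|_{H^r}$. By \eqref{D}, $\|v'-v\|_{H^r}\leq C\mathcal N_r$ and $\mathcal N_1\leq C\delta$. The set $\cK$ is bounded in $H^s$, and $\|fg\|_{H^r}\leq C\|f\|_{H^r}\|g\|_{H^{\max(r,1)}}$ for $r\geq0$. So \eqref{D} also gives
\[
\mathcal N_{r+1}\leq C\mathcal N_{\max(r,1)},\qquad0\leq r\leq s .
\]
Using this for $r=s-\lfloor s\rfloor,\dots,s-1,s$, we get $\mathcal N_{s+1}\leq C\delta$.
\end{proof}

\paragraph{The flow.}
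We extract the frequencies from the time one map. Let $T_1:=T(1,\cdot\,;u_0)$. The vector $T_1\psi^0$ is a nowhere vanishing holomorphic eigenvector of $M(\cdot\,;u(1))$. It has the same determinant $d$ as $\psi^0$, because $\det T_1=1$. Lemma \ref{lem:exist}, applied to $\psi^0$ and to $T_1\psi^0$, yields frames $\psi^{(0)}$ of $u_0$ and $\psi^{(1)}$ of $u(1)$, both with divisor $B$, and a holomorphic function $\Omega$ on $\widetilde\Sigma$ such that
\begin{equation}\label{Omega}
T_1\psi^{(0)}=e^{\Omega}\psi^{(1)} .
\end{equation}
The function $h:=\Re\Omega$ is single valued and harmonic on $\Sigma$. Hence $\Omega\circ g=\Omega+i\omega(g)$ for a homomorphism $\omega:\Gamma\to\R$. We need three more properties.
\begin{itemize}
\item[(a)] $h\circ\tau=-h$. This follows from \eqref{Omega} and (F3) by taking determinants.
\item[(b)] $|h|\leq\log|T_1|-\frac12\log|B|$, by \eqref{Omega}, \eqref{twosided} and (a). Since $T_1$ is unitary on $\R$, $h\to0$ as $\lambda$ approaches a real point. Moreover $|h|\leq Cn^2$ over $I_n$.
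\item[(c)] On $\Pi_j$ the function $\Omega-(-1)^j\Lambda$ has bounded real part, and it tends to a constant $i\omega_j\in i\R$ as $y\to\infty$. Indeed $e^\Omega=a_jf_j^{(0)}/f_j^{(1)}$ by \eqref{Tasy} and \eqref{fj}, and \eqref{cj} applies.
\end{itemize}
We define $\vartheta_t:=(e^{-it\omega},e^{-it\omega_1},e^{-it\omega_2})\in\mathfrak T$, and we let $\cA$ act on each algebra $E_z$ as multiplication by $-\Omega$.

\begin{lemma}\label{lem:flow}
Let $(v,\psi)\in\cX$ have coordinates $(\theta,W)$, and let $t\in\R$. Put
\[
\psi_t:=e^{-t\Omega}\,T(t,\lambda;v)\,\psi .
\]
Then $(v(t),\psi_t)\in\cX$, and its coordinates are $(\vartheta_t\theta,e^{t\cA}W)$.
\end{lemma}

\begin{proof}
Condition (F1) follows from Lemma \ref{lem:T}, and (F2) holds with the character $e^{-it\omega}\chi$. The determinant in (F3) keeps its modulus, by (a) and $\det T=1$.

To prove $|\psi_t|\leq1$, let $\varphi(\lambda)$ be the maximum of $\log|\psi_t|=\log|T\psi|-th$ over the points of $\Sigma$ lying over $\lambda$. This function is subharmonic on $\C_+$. Its upper limit at each real point is at most zero, by (b) and because $T$ is unitary on $\R$. It is bounded above on $\Pi$ by \eqref{Tasy} and (c). It is at most $Cn^2$ on $I_n$ by Lemma \ref{lem:T} and (b). Lemma \ref{lem:PL} gives $\varphi\leq0$.

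The coefficients \eqref{fj} of $\psi_t$ are $e^{-t\Omega}a_jf_j$. By \eqref{Tasy} and (c) they tend to $e^{-it\omega_j}c_j$ as $y\to\infty$. Finally $T$ is holomorphic and invertible on $D_z$, so the components of $T\psi$ generate the same subspace $W_z$ as those of $\psi$. The subspace associated with $\psi_t$ is therefore $e^{-t\Omega}W_z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coord}]
We have shown that $\cX$ is compact, that $u_0\in\cP(\cX)$, and that $\Phi$ is continuous. Injectivity and item (ii) are Lemma \ref{lem:rigid}, and item (i) is Lemma \ref{lem:flow}. If $S$ is empty, then $E=\{0\}$ by definition. If $z\in S$ is a double zero, then $\Sigma$ is not branched over $z$, and $m_z\leq1$ by \eqref{A}. So $E_z$ is either $\{0\}$ or $\C\oplus\C$ with the componentwise product, and $\cA$ is diagonal on it. This proves (iii).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:T}}\label{app:T}

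Let first $v$ be any smooth function with $\|v\|\leq\|u_0\|+1$, and let $\alpha,\Lambda$ be computed from $v$. Equation \eqref{nls} is the compatibility condition $U_t-V_x+[U,V]=0$, where
\[
V:=\begin{pmatrix}-2i\lambda^2+i|v|^2&2\lambda v+iv_x\\-2\lambda\bar v+i\bar v_x&2i\lambda^2-i|v|^2\end{pmatrix}.
\]
Let $T$ solve $T_t=V|_{x=0}\,T$ with $T|_{t=0}=I$. Then $T$ is entire of order at most two, $\det T=1$ and $T^\sharp=T$. The matrix $Y(x;v(t))T(t)$ solves both equations of the Lax pair, and $M(\cdot\,;v(t))T=TM(\cdot\,;v)$. In particular $\alpha$ is conserved. On $\Pi$ the matrix $T$ maps eigenvectors to eigenvectors with the same eigenvalue, which gives the first identity in \eqref{Tasy}.

Let $\phi(t,x)$ be the solution of $\phi_x=U\phi$, $\phi_t=V\phi$ whose value at $(0,0)$ is the second column of $\Xi_v$. Then $\phi=\phi_2\,(r_2,1)^{\mathsf T}$, where $r_2$ is computed from $v(t)$, and $a_2=\phi_2(t,0)$. Moreover
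\[
\partial_x\log\phi_2=i\lambda-\bar vr_2,\qquad\partial_t\log\phi_2=2i\lambda^2-i|v|^2+(-2\lambda\bar v+i\bar v_x)r_2 .
\]
We integrate the second identity in $x$, integrate by parts, and eliminate $\partial_xr_2$ by \eqref{riccati}. This gives
\[
\frac d{dt}\int_0^1\log\phi_2\,dx=\Lambda-i\int_0^1(\bar vr_2)^2\,dx .
\]
By the first identity, $\int_0^1\log\phi_2\,dx=\log\phi_2(t,0)+\frac{i\lambda}2-\int_0^1(1-x)\bar vr_2\,dx$. Therefore
\[
\log a_2=t\Lambda-i\int_0^t\!\!\int_0^1(\bar vr_2)^2\,dx\,dt'+\Big[\int_0^1(1-x)\,\bar vr_2\,dx\Big]_0^t=t\Lambda+O\big((1+|t|)y^{-1/2}\big).
\]
The constant depends only on the bound for $\|v\|$. Since $a_1a_2=\det\Xi_v/\det\Xi_{v(t)}=e^{O(1/y)}$, we obtain \eqref{Tasy}.

It follows that $\log|T|\leq C(1+|\lambda|^2)$ on $\Pi$, where $C$ depends only on $t$ and on the bound for $\|v\|$. On $\R$ we have $|T|=1$. The function $e^{-C\lambda^2}T$ is of finite order and is uniformly bounded on the two lines $y=0$ and $y=y_0$. By the Phragm\'en--Lindel\"of principle it obeys the same bound between them. This proves the estimate in the strip, with a constant of the same kind.

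Now let $v\in\cK$, and take smooth $v^k\to v$ in $L^2$ with $\|v^k\|\leq\|u_0\|+1$. Then $v^k(t)\to v(t)$ in $L^2$. By the estimates above and by symmetry, the corresponding matrices $T^k$ are locally uniformly bounded on $\C$. Let $T$ be the limit of a subsequence. The objects $M$, $\Xi$ and $\Lambda$ depend continuously on the potential in $L^2$, so all the stated properties pass to the limit. \qed

\section{Technical results}\label{app:tech}

\begin{lemma}\label{lem:PL}
Let $\varphi$ be subharmonic on $\C_+$, with upper limit at most zero at every real point. Suppose that $\varphi$ is bounded above on $\Pi$, and that $\varphi\leq Cn^2$ on $I_n$ for large $|n|$. Then $\varphi\leq0$.
\end{lemma}

\begin{proof}
For $0\leq y\leq y_0$ we have $\Re\cosh(\lambda/y_0)\geq\cos(1)\cosh(\Re\lambda/y_0)$. Apply the maximum principle to $\varphi-\varepsilon\Re\cosh(\lambda/y_0)$ on the rectangle between $I_{-n}$ and $I_n$. Letting $n\to\infty$ and then $\varepsilon\to0$, we find that $\varphi$ is bounded above in the strip, hence on $\C_+$. The claim follows from the maximum principle for subharmonic functions bounded above in a half plane.
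\end{proof}

\begin{lemma}\label{lem:gr}
Let $\cA$ be a linear operator on a finite dimensional Hermitian space $E$, and let $W\in\Gr_m(E)$. There exist a one parameter group $\kappa_t=(e^{it\beta_1},\dots,e^{it\beta_l})$, with $\beta_j\in\R$, and a continuous map $\cW$ from its closure to $\Gr_m(E)$, such that \eqref{grass} holds with $W_+=\cW(1)$. If $\cA$ is diagonalizable, the decay in \eqref{grass} is exponential.
\end{lemma}

\begin{proof}
The Pl\"ucker map embeds $\Gr_m(E)$ as a compact submanifold of $\mathbb P(\bigwedge^mE)$, so the two distances are equivalent. Let $\mathbf w$ represent $W$, and let $e^{t\hat\cA}$ be the group induced by $e^{t\cA}$ on $\bigwedge^mE$. Decompose $\mathbf w=\sum_b\mathbf w_b$ into nonzero generalized eigenvectors of $\hat\cA$ with distinct eigenvalues $b$. Let $r$ be the largest real part of these eigenvalues. Let $k$ be the largest integer such that $(\hat\cA-b)^k\mathbf w_b\neq0$ for some $b$ with $\Re b=r$. Then, as $t\to+\infty$,
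\[
e^{t\hat\cA}\mathbf w=t^ke^{rt}\Big(\sum_{j=1}^le^{it\beta_j}\mathbf v_j+O(1/t)\Big),
\]
where the $\mathbf v_j$ are the nonzero vectors among the $(\hat\cA-b)^k\mathbf w_b/k!$ with $\Re b=r$. By the choice of $k$ they are eigenvectors of $\hat\cA$, with distinct eigenvalues $r+i\beta_j$. If $\cA$ is diagonalizable, then so is $\hat\cA$, and the error term is exponentially small.

The $\mathbf v_j$ are linearly independent, so the norm of $\sum_j\kappa_j\mathbf v_j$ is bounded below for $\kappa\in(S^1)^l$. Let $\cW(\kappa)$ be the line spanned by this vector. Then $\cW$ is continuous, $e^{t\hat\cA}\cW(1)=\cW(\kappa_t)$, and the distance from $e^{t\cA}W$ to $\cW(\kappa_t)$ decays as claimed. Each point $\kappa$ in the closure of the group is a limit of points $\kappa_{t_n}$ with $t_n\to+\infty$. Hence $\cW(\kappa)=\lim e^{t_n\cA}W$ belongs to $\Gr_m(E)$.
\end{proof}

\begin{thebibliography}{99}
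\small

\bibitem{AD} M.~B. Abrahamse and R.~G. Douglas. A class of subnormal operators related to multiply-connected domains. \emph{Adv. Math.} 19 (1976), 106--148.

\bibitem{AK} N.~N. Akhmediev and V.~I. Korneev. Modulation instability and periodic solutions of the nonlinear Schr\"odinger equation. \emph{Theoret. Math. Phys.} 69 (1986), 1089--1093.

\bibitem{B93} J.~Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations. \emph{Geom. Funct. Anal.} 3 (1993), 107--156.

\bibitem{B94} J.~Bourgain. Periodic nonlinear Schr\"odinger equation and invariant measures. \emph{Comm. Math. Phys.} 166 (1994), 1--26.

\bibitem{DM} P.~Djakov and B.~Mityagin. Instability zones of periodic 1-dimensional Schr\"odinger and Dirac operators. \emph{Russian Math. Surveys} 61 (2006), 663--766.

\bibitem{EFM} N.~Ercolani, M.~G. Forest and D.~W. McLaughlin. Geometry of the modulational instability. III. Homoclinic orbits for the periodic sine-Gordon equation. \emph{Phys. D} 43 (1990), 349--384.

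\bibitem{LP} Failure of time almost periodicity for KdV and the defocusing cubic NLS with smooth limit-periodic initial data. Preprint, arXiv:2612.10534 (2026).

\bibitem{Fo} O.~Forster. \emph{Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{GK} B.~Gr\'ebert and T.~Kappeler. \emph{The Defocusing NLS Equation and Its Normal Form}. European Mathematical Society, 2014.

\bibitem{GS} P.~G. Grinevich and P.~M. Santini. The finite gap method and the analytic description of the exact rogue wave recurrence in the periodic NLS Cauchy problem. 1. \emph{Nonlinearity} 31 (2018), 5258--5308.

\bibitem{IK} A.~R. Its and V.~P. Kotlyarov. Explicit formulas for solutions of a nonlinear Schr\"odinger equation. \emph{Dokl. Akad. Nauk Ukrain. SSR Ser. A} (1976), no.~11, 965--968.

\bibitem{KLTZ} T.~Kappeler, P.~Lohrmann, P.~Topalov and N.~T. Zung. Birkhoff coordinates for the focusing NLS equation. \emph{Comm. Math. Phys.} 285 (2009), 1087--1107.

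\bibitem{KST} T.~Kappeler, F.~Serier and P.~Topalov. On the characterization of the smoothness of skew-adjoint potentials in periodic Dirac operators. \emph{J. Funct. Anal.} 256 (2009), 2069--2112.

\bibitem{KT18} T.~Kappeler and P.~Topalov. On the non-existence of local Birkhoff coordinates for the focusing NLS equation. arXiv:1807.02455.

\bibitem{KT20} T.~Kappeler and P.~Topalov. Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation. Preprint (2020).

\bibitem{KP} S.~Kuksin and G.~Perelman. Vey theorem in infinite dimensions and its application to KdV. \emph{Discrete Contin. Dyn. Syst.} 27 (2010), 1--24.

\bibitem{LRS} J.~L. Lebowitz, H.~A. Rose and E.~R. Speer. Statistical mechanics of the nonlinear Schr\"odinger equation. \emph{J. Statist. Phys.} 50 (1988), 657--687.

\bibitem{LM} Y.~Li and D.~W. McLaughlin. Morse and Melnikov functions for NLS PDE's. \emph{Comm. Math. Phys.} 162 (1994), 175--214.

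\bibitem{Mas} A.~Maspero. Tame majorant analyticity for the Birkhoff map of the defocusing Nonlinear Schr\"odinger equation on the circle. arXiv:1707.01668.

\bibitem{Pr} E.~Previato. Hyperelliptic quasi-periodic and soliton solutions of the nonlinear Schr\"odinger equation. \emph{Duke Math. J.} 52 (1985), 329--377.

\bibitem{Sch} M.~U. Schmidt. Integrable systems and Riemann surfaces of infinite genus. \emph{Mem. Amer. Math. Soc.} 122 (1996), no.~581.

\bibitem{SW} G.~Segal and G.~Wilson. Loop groups and equations of KdV type. \emph{Publ. Math. IH\'ES} 61 (1985), 5--65.

\bibitem{SY} M.~Sodin and P.~Yuditskii. Almost periodic Jacobi matrices with homogeneous spectrum, infinite dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions. \emph{J. Geom. Anal.} 7 (1997), 387--435.

\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Phys. JETP} 34 (1972), 62--69.

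\end{thebibliography}

\end{document}
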